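# The sharp constant for edge expansion and for sparsifying the clique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_*=0.7631\ldots$ be the Parisi constant. We prove that the best possible edge expansion of large $d$-regular graphs is $d/2-(P_*+o(1))\sqrt d$. This determines the constant in Alon's 1997 theorem. We also determine the best error with which a weighted graph of average degree $d$ can sparsify the complete graph. It is $(2P_*+o(1))/\sqrt d$ for cut sparsifiers and $(2+o(1))/\sqrt d$ for spectral sparsifiers. The last statement proves a conjecture of Srivastava and Trevisan. Following Hoppen and Wormald, we transfer a result from random to deterministic graphs by a local algorithm. Our transfer needs no girth assumption.

## 1. Introduction

### 1.1 Edge expansion

For a graph $G$ on $n$ vertices, let
$$h(G)=\min_{0<|S|\le n/2}\frac{e(S,S^c)}{|S|}.$$
Let $\operatorname{minbis}(G)$ and $\operatorname{maxbis}(G)$ be the least and greatest values of $e(S,S^c)$ with $|S|=\lfloor n/2\rfloor$. How large can $h(G)$ be for a large $d$-regular graph? The known results are as follows.

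- Bollobás [5] showed that random $d$-regular graphs have $h\ge d/2-\sqrt{d\ln2}$. Dembo, Montanari and Sen [10] showed that their minimum bisection is $\big(d/4-(P_*+o(1))\sqrt d/2\big)n$.
- Alon [1] proved that every sufficiently large $d$-regular graph has $h\le d/2-c\sqrt d$ for an absolute constant $c>0$. This is tight up to the value of $c$.
- The best constant we know of for all graphs is $c=2/\pi-o(1)$, where $2/\pi=0.6366\ldots$. It follows from recent work of Gaspers [15]. Lyons [21] had obtained it for graphs of large girth.
- For locally treelike graphs, El Alaoui, Montanari and Sellke [12] obtained $c=P_*-o(1)$. They assumed a property of the Sherrington–Kirkpatrick model that has since been proved [7].

We obtain the sharp constant for all graphs.

**Theorem 1.** For every $\varepsilon>0$ there are $d_0$ and $C$ such that every $d$-regular graph $G$ with $d\ge d_0$ and $n\ge d^C$ vertices satisfies
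$$\operatorname{minbis}(G)\le\Big(\frac d4-(P_*-\varepsilon)\frac{\sqrt d}2\Big)n,\qquad h(G)\le\frac d2-(P_*-\varepsilon)\sqrt d,$$
$$\operatorname{maxbis}(G)-\operatorname{minbis}(G)\ge(P_*-\varepsilon)\sqrt d\,n .$$
Conversely, for fixed $d\ge d_0$, a random $d$-regular graph a.a.s. has $h\ge d/2-(P_*+\varepsilon)\sqrt d$.

Here "a.a.s." means with probability tending to 1 as $n\to\infty$. A polynomial lower bound on $n$ is necessary. Incidence graphs of generalised quadrangles have $n\sim2d^3$ and second eigenvalue $\sqrt{2(d-1)}$, so they have $h\ge d/2-0.708\sqrt d$.

### 1.2 Sparsifiers

Let $K$ be the complete graph on $n$ vertices with edge weights $1/(n-1)$. Write $\mathcal L_H$ for the Laplacian of a graph $H$ with nonnegative edge weights. Call $H$ a *$\delta$-spectral sparsifier* if
$$(1-\delta)\,x^{\mathsf T}\mathcal L_Kx\le x^{\mathsf T}\mathcal L_Hx\le(1+\delta)\,x^{\mathsf T}\mathcal L_Kx \tag{1}$$
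for all $x\in\mathbb R^n$. Call it a *$\delta$-cut sparsifier* if (1) holds for all $x\in\{\pm1\}^n$. Suppose $H$ has at most $dn/2$ edges.

For cut sparsifiers, the known lower bound is $\delta=\Omega(1/\sqrt d)$ [2]. Chen, Shi and Trevisan [6] showed that random regular graphs achieve $(1.595\ldots+o(1))/\sqrt d$. They suggested that the true constant for these graphs is $2P_*=1.526\ldots$. We confirm this, and show that no weighted graph does better.

**Theorem 2.** For every $\varepsilon>0$ there are $d_0$ and $C$ such that the following hold for $d\ge d_0$.

(a) If $n\ge d^C$, every $\delta$-cut sparsifier with at most $dn/2$ edges has $\delta\ge(2P_*-\varepsilon)/\sqrt d$.

(b) A random $d$-regular graph with edge weights $n/(d(n-1))$ is a.a.s. a $(2P_*+\varepsilon)/\sqrt d$-cut sparsifier.

For spectral sparsifiers, random regular graphs achieve $\delta=2/\sqrt d$ by Friedman's theorem [14]. Batson, Spielman and Srivastava [4] proved the lower bound $(1-o(1))/\sqrt d$. Srivastava and Trevisan [24] proved $(2-o(1))/\sqrt d$ for graphs of large girth and conjectured it in general. This is the asymptotic form of a conjecture in [4]. Further special cases were proved in [6].

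**Theorem 3.** For every $\varepsilon>0$ there are $d_0$ and $C$ such that, for $d\ge d_0$ and $n\ge d^C$, every $\delta$-spectral sparsifier with at most $dn/2$ edges has $\delta\ge(2-\varepsilon)/\sqrt d$.

**External inputs.** The proof of Theorem 3 is self-contained. So are the proofs of the deterministic bounds in Theorems 1 and 2(a) with $P_*$ replaced by
$$\kappa_0=\frac2\pi\int_0^1(1-t^2)^{-1/4}\,dt=0.7627\ldots .$$
To reach $P_*$ itself we use the 2026 preprint [7], as stated in Fact A. The statements about random graphs also use theorems of Friedman and of Jagannath and Sen (Fact B).

### 1.3 Method

Hoppen and Wormald [16] take an algorithm designed for random regular graphs and run it in a bounded number of local rounds, on a schedule fixed in advance. Large girth forces the local statistics to agree with those in the random graph. Taking expectations then gives a deterministic theorem.

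We do this for the martingale behind the algorithms of Montanari [22] and of [12]. In each round every vertex receives a standard Gaussian increment. Only the correlations between the increments depend on the graph. Each vertex therefore follows exactly the prescribed law, whatever short cycles are present. Three further ingredients replace the girth assumption.

1. Either a very good partition exists already, or all local random fields satisfy a mixing inequality (Lemma 7).
2. Square roots of random walk distributions, twisted by a logarithmic phase, give two covariance matrices whose difference on edges is as large as on a tree (Lemma 8).
3. The processes driven by these two matrices look alike on every bounded set of vertices. The contribution of short cycles therefore cancels in the difference (Lemma 10).

Choosing increments adaptively is in the spirit of Hessian ascent [25, 18]. Square roots of walk probabilities appear as test vectors in [24].

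## 2. Schedules

Let $B$ be a standard Brownian motion on $[0,1]$. A *schedule* is a nonnegative process $(v_s)$, predictable for the filtration of $B$, such that

- $\mathbb Ev_s^2=1$ for almost every $s$, and
- the martingale $M_t=\int_0^tv_s\,dB_s$ satisfies $|M_1|\le1$.

Its *value* is $\kappa=\int_0^1\mathbb Ev_s\,ds=\mathbb E[M_1B_1]\le1$.

**An explicit schedule.** Take $M_t=\mathbb E[\operatorname{sign}B_1\mid\mathcal F_t]$, which is the Krivine diffusion of [13] up to a time change. Then $dM_t=y_t\,dB_t$, where
$$y_t=\frac{2\,e^{-B_t^2/(2(1-t))}}{\sqrt{2\pi(1-t)}},\qquad\mathbb Ey_t=\sqrt{\frac2\pi},\qquad r(t):=\mathbb Ey_t^2=\frac2{\pi\sqrt{1-t^2}}.$$
Use the clock $s=\int_0^tr$ and the Brownian motion $\int_0^t\sqrt r\,dB$. Then $y_t/\sqrt{r(t)}$ is a schedule. Its value is $\int_0^1\mathbb Ey_t\,\sqrt{r(t)}\,dt=\kappa_0$.

**The Parisi schedule.** Let $\gamma:[0,1)\to[0,\infty)$ be nondecreasing, right-continuous and integrable. Let $\Phi=\Phi_\gamma$ solve
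$$\Phi_t+\tfrac12\big(\Phi_{xx}+\gamma(t)\Phi_x^2\big)=0,\qquad\Phi(1,x)=|x|, \tag{2}$$
and put $\mathcal P(\gamma)=\Phi_\gamma(0,0)-\frac12\int_0^1t\gamma(t)\,dt$. The Parisi constant is $P_*=\min_\gamma\mathcal P(\gamma)$.

We use the following standard facts [3, 8]. The function $\Phi$ is continuous, and it is even, convex and 1-Lipschitz in $x$. Its spatial derivatives are bounded on $[0,t]\times\mathbb R$ for each $t<1$. The functional $\mathcal P$ is continuous in $L^1$, so $P_*$ is also its infimum over step functions.

**Fact A.** Let $\gamma$ minimise $\mathcal P$, and let $dX_t=\gamma(t)\Phi_x(t,X_t)\,dt+dB_t$ with $X_0=0$. Then $\mathbb E\,\Phi_x(t,X_t)^2=t$ for every $t$ in the support of $d\gamma$ [8, Proposition 3]. This support is all of $[0,1)$ [7, Theorem 1.3].

The support theorem builds on work of Lopatto [20]; see also [23].

**Lemma 4.** There is a schedule of value $P_*$.

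*Proof.* Put $M_t=\Phi_x(t,X_t)\in[-1,1]$ and $v_t=\Phi_{xx}(t,X_t)\ge0$. Itô's formula and (2) give $dM_t=v_t\,dB_t$, with $M_0=0$. By Fact A we have $\mathbb EM_t^2=t$, so $v$ is a schedule.

Itô's formula also gives $d\Phi(t,X_t)=\frac12\gamma M_t^2\,dt+M_t\,dB_t$. Hence $\mathbb E|X_1|=\Phi(0,0)+\frac12\int_0^1t\gamma$. The limit $M_1$ is a subgradient of $|\cdot|$ at $X_1$, so
$$\mathbb E|X_1|=\mathbb E[M_1X_1]=\mathbb E[M_1B_1]+\int_0^1t\gamma(t)\,dt .$$
Comparing the two expressions gives $\mathbb E[M_1B_1]=\mathcal P(\gamma)=P_*$. ∎

Write $\operatorname{clip}(z)$ for the point of $[-1,1]$ nearest to $z$.

**Lemma 5.** Given a schedule of value $\kappa$ and $\eta>0$, there are an integer $T$, a number $b\ge1$ and continuous functions $\upsilon_t:\mathbb R^t\to[1/b,b]$, $0\le t<T$, with the following property. Let $\xi_1,\dots,\xi_T$ be independent standard Gaussians. Evaluate $\upsilon_t$ at $(\xi_1,\dots,\xi_t)$, and put $a_t=\mathbb E\upsilon_t$ and $Z=T^{-1/2}\sum_{t<T}\upsilon_t\,\xi_{t+1}$. Then
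$$\mathbb E\upsilon_t^2=1,\qquad\frac1T\sum_{t<T}a_t\ge\kappa-\eta,\qquad\|Z-\operatorname{clip}Z\|_2\le\eta .$$
In particular, $\upsilon_0=1$.

*Proof.* Let $T=2^k$, and let $\xi_1,\dots,\xi_T$ be the normalised increments of $B$ on the grid of mesh $1/T$. Consider the processes which, on each interval $(t/T,(t+1)/T]$, equal a function of $\xi_1,\dots,\xi_t$. The corresponding $\sigma$-algebras increase with $k$ and generate the predictable $\sigma$-algebra. So the conditional expectations of $v$ on them are nonnegative and converge to $v$ in $L^2(\Omega\times[0,1])$.

Approximating once more, we find such a process within distance $\eta/2$ of $v$ whose values $\tilde\upsilon_t$ are continuous functions lying between two positive constants. Put $\upsilon_t=\tilde\upsilon_t/\|\tilde\upsilon_t\|_2$. For almost every $s\in(t/T,(t+1)/T]$,
$$\|\upsilon_t-\tilde\upsilon_t\|_2=\big|\,\|v_s\|_2-\|\tilde\upsilon_t\|_2\big|\le\|v_s-\tilde\upsilon_t\|_2 .$$
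The normalised process is therefore within $\eta$ of $v$. This gives the bound on $\sum a_t$. Itô's isometry gives $\|Z-M_1\|_2\le\eta$, and $|M_1|\le1$ gives the last claim. ∎

## 3. The transfer theorem

Call an $n\times n$ matrix $W=(w_{ij})$ *$d$-admissible* if it is symmetric and nonnegative, has zero diagonal, has at most $dn$ nonzero entries, and has all row sums in $[1-4/\sqrt d,\,1]$. For a random vector $X$, put
$$Q(X)=\mathbb E\,X^{\mathsf T}WX,\qquad\text{and let}\quad\beta=n/\sqrt d .$$

**Theorem 6.** Fix a schedule of value $\kappa$ and $\varepsilon\in(0,1)$. There are $d_0$ and $C$ such that, for every $d\ge d_0$ and every $d$-admissible $W$, there exist random vectors $\sigma^\pm\in\{\pm1\}^n$ and $g^\pm\in\mathbb R^n$ with
$$Q(\sigma^+)\ge(2\kappa-\varepsilon)\beta,\qquad Q(\sigma^+)-Q(\sigma^-)\ge(4\kappa-\varepsilon)\beta,\qquad Q(g^+)-Q(g^-)\ge(4-\varepsilon)\beta .$$
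Each of the four vectors $X$ satisfies
$$\mathbb EX_i^2=1\ \text{ for all }i,\qquad\mathbb E\Big(\sum_iX_i\Big)^2\le d^Cn. \tag{3}$$

The proof occupies this section. Put $\eta=\varepsilon/100$ and take $T,b,\upsilon_t,a_t$ from Lemma 5. Put $L=\lceil1/\eta\rceil$ and $R=TL$.

The notation $O(\cdot)$ and $o(\cdot)$ refers to $d\to\infty$ with these parameters fixed. **All estimates are uniform in $n$, in $W$ and in the vertices involved.**

### 3.1 Local fields and a dichotomy

Define a symmetric stochastic matrix $p$ on $V=\{1,\dots,n\}$ by
$$p_{ij}=\min(w_{ij},3/d)\,\mathbf 1\{w_{ij}\ge1/(3d)\}\quad(i\ne j),\qquad p_{ii}=1-\sum_{j\ne i}p_{ij}.$$
For every $z\ge0$,
$$z\sqrt{\min(z,3)}\;\mathbf 1\{z\ge1/3\}\ge(3z-1)/2 .$$
This is clear for $z<1/3$ and for $z>3$. In between, it is the tangent line inequality for $z^{3/2}$ at $1$. Apply it with $z=dw_{ij}$ and sum over the nonzero entries of $W$:
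$$\sum_{i,j}w_{ij}\sqrt{p_{ij}}\ \ge\ \frac{3\sum_{i,j}w_{ij}-n}{2\sqrt d}\ \ge\ \Big(1-\frac6{\sqrt d}\Big)\beta . \tag{4}$$

Measure distances in the graph whose edges are the pairs $i\ne j$ with $p_{ij}>0$. Its maximum degree is at most $3d$.

Give each vertex $x$ a *label*, consisting of standard Gaussians $\zeta_{x,t},\zeta'_{x,t}$ for $1\le t\le T$ and one uniform variable. All these variables are independent. A square-integrable random vector $Y$ is *local* if each $Y_i$ is a function of the labels within distance $R$ of $i$.

Coordinates of a local vector at distance more than $2R$ are independent. So a centred local vector with unit variances satisfies (3) with $C=4R$, once $d\ge4$. All four of our vectors will be of this kind.

Define
$$\Lambda=\max\sum_{i,j}w_{ij}\langle f_i,f_j\rangle ,$$
where each $f_i\in\mathbb R^V$ is nonnegative, has Euclidean norm at most 1, and is supported within distance $R$ of $i$.

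**Lemma 7.** For local vectors $Y$ and $Y'$,
$$\sum_{i,j}w_{ij}\,|\operatorname{Cov}(Y_i,Y'_j)|\le\Lambda\,\max_i\|Y_i\|_2\,\max_j\|Y'_j\|_2 .$$

*Proof.* We may assume that both maxima equal 1. Reveal the labels in the order $1,\dots,n$, and let $\Delta_xY_i$ be the increment of the Doob martingale of $Y_i$ at step $x$. Put $f_i(x)=\|\Delta_xY_i\|_2$, and define $f'_i$ from $Y'$ in the same way.

These vectors have norm at most 1 and are supported within distance $R$ of $i$. Orthogonality of martingale increments gives $|\operatorname{Cov}(Y_i,Y'_j)|\le\langle f_i,f'_j\rangle$.

Define $k_i=\sqrt{(f_i^2+f_i'^2)/2}$ coordinatewise. The vectors $k_i$ are allowed in the definition of $\Lambda$. By Cauchy–Schwarz, $k_ik_j\ge(f_if'_j+f'_if_j)/2$ coordinatewise. Sum this against the symmetric weights $w_{ij}$. ∎

**Suppose first that $\Lambda>7\beta$.** Take maximising vectors $f_i$. By increasing $f_i(i)$ we may assume that they are unit vectors. Put $g^+_i=\sum_xf_i(x)\zeta_{x,1}$ and $\sigma_i^+=\operatorname{sign}g_i^+$. Then
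$$\mathbb E\sigma_i^+\sigma_j^+=\tfrac2\pi\arcsin\langle f_i,f_j\rangle\ge\tfrac2\pi\langle f_i,f_j\rangle .$$
So $Q(g^+)$ and $Q(\sigma^+)$ both exceed $4\beta$. Let $g^-=\sigma^-$ consist of independent uniform signs, for which $Q=0$. This proves Theorem 6 in this case.

**From now on we assume that**
$$\Lambda\le7\beta. \tag{5}$$

### 3.2 Two covariance matrices

For $u\in[1/b,b]^V$, define a stochastic matrix $P=P(u)$ by
$$N_i=p_{ii}+\sum_{j\ne i}p_{ij}u_j^2,\qquad P_{ij}=\frac{p_{ij}u_j^2}{N_i}\quad(j\ne i),\qquad P_{ii}=\frac{p_{ii}}{N_i}.$$
Define probability measures on $V$ by
$$\mu_i=\frac1L\sum_{\ell=0}^{L-1}P^\ell(i,\cdot),\qquad\bar\mu_i=\frac1L\sum_{\ell=0}^{L-1}p^\ell(i,\cdot).$$
We have $N_i\in[b^{-2},b^2]$, so $b^{-4}p\le P\le b^4p$ entrywise. Hence
$$b^{-4L}\bar\mu_i\le\mu_i\le b^{4L}\bar\mu_i. \tag{6}$$

Define the phase
$$\theta_i(x)=\pi\,\frac{\log\bar\mu_i(x)}{\log d},$$
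with $\theta_i(x)=0$ when $\bar\mu_i(x)=0$. It does not depend on $u$. Put
$$\rho^+_{ij}(u)=\sum_x\sqrt{\mu_i(x)\mu_j(x)},\qquad\rho^-_{ij}(u)=\sum_x\sqrt{\mu_i(x)\mu_j(x)}\,\cos\big(\theta_i(x)-\theta_j(x)\big).$$
Also put $\bar\rho_{ij}=\sum_x\sqrt{\bar\mu_i(x)\bar\mu_j(x)}\le1$. Taking $f_i=\sqrt{\bar\mu_i}$ in the definition of $\Lambda$ gives
$$\sum_{i,j}w_{ij}\bar\rho_{ij}\le7\beta. \tag{7}$$

**Lemma 8.** The following hold uniformly in $u$.

(a) For all $i,j$, we have $|\rho_{ij}^-|\le\rho^+_{ij}$ and $\rho^+_{ij}-\rho^-_{ij}=O(1/\log^2d)$.

(b) For $i\ne j$,
$$\rho^+_{ij}-\rho^-_{ij}\ \ge\ 2(1-\eta)\big(\sqrt{P_{ij}}+\sqrt{P_{ji}}\big)-o(1)\big(d^{-1/2}+\bar\rho_{ij}\big).$$

*Proof.* (a) The first claim is immediate. For $y,z>0$ we have $\sqrt{yz}\,\log^2(y/z)\le4(y+z)$, because $2\cosh(s/2)\ge s^2/4$. Combine this with (6) and $1-\cos s\le s^2/2$:
$$\rho^+_{ij}-\rho^-_{ij}\le\frac{2\pi^2b^{4L}}{\log^2d}\sum_x\big(\bar\mu_i(x)+\bar\mu_j(x)\big)=O(1/\log^2d).$$

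(b) If $p_{ij}=0$, this follows from (a). Otherwise $P_{ij}$ and $P_{ji}$ are both $\Theta(1/d)$.

Let $\nu_j=\frac1L\sum_{\ell=0}^{L-2}P^\ell(j,\cdot)$. This measure has mass $1-1/L\ge1-\eta$. Considering walks from $i$ whose first step is to $j$, we get
$$\mu_i\ge P_{ij}\nu_j,\qquad\mu_j\ge\nu_j,\qquad\text{and hence}\qquad\sqrt{\mu_i\mu_j}\ge\sqrt{P_{ij}}\;\nu_j. \tag{8}$$

Put $\omega=\log d$ and
$$A_{ij}=\Big\{x:\ \bar\mu_j(x)>0,\ \ \frac d\omega\,\bar\mu_i(x)\le\bar\mu_j(x)\le d\omega\,\bar\mu_i(x)\Big\}.$$
The sets $A_{ij}$ and $A_{ji}$ are disjoint. On each of them $|\theta_i-\theta_j|=\pi+o(1)$. All terms of the sum defining $\rho^+_{ij}-\rho^-_{ij}$ are nonnegative, so (8) gives
$$\rho^+_{ij}-\rho^-_{ij}\ge(2-o(1))\Big(\sqrt{P_{ij}}\,\nu_j(A_{ij})+\sqrt{P_{ji}}\,\nu_i(A_{ji})\Big). \tag{9}$$

Now let $x\notin A_{ij}$ with $\nu_j(x)>0$. There are two cases.

- If $\bar\mu_j(x)>d\omega\,\bar\mu_i(x)$, then (8) and (6) give $\nu_j(x)\le\mu_i(x)/P_{ij}=O(1/\omega)\,\bar\mu_j(x)$.
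- If $\bar\mu_j(x)<(d/\omega)\,\bar\mu_i(x)$, then (6) gives $\nu_j(x)=O(\bar\mu_j(x))=O(\sqrt{d/\omega})\sqrt{\bar\mu_i(x)\bar\mu_j(x)}$.

Summing over such $x$, we obtain
$$\sqrt{P_{ij}}\,\nu_j(A_{ij})\ge(1-\eta)\sqrt{P_{ij}}-O\big(d^{-1/2}\omega^{-1}+\bar\rho_{ij}\,\omega^{-1/2}\big).$$
The same holds with $i$ and $j$ exchanged. Substitute both bounds into (9). ∎

### 3.3 The two processes

For each sign we define variables $\xi^\pm_{i,t}$, $1\le t\le T$, by induction on $t$. After $t$ rounds, let $u^\pm_t\in[1/b,b]^V$ be the vector with coordinates
$$u^\pm_{i,t}=\upsilon_t(\xi^\pm_{i,1},\dots,\xi^\pm_{i,t}).$$
Let $\mu_i^\pm$ be the measures of Section 3.2 for $u=u_t^\pm$, and put
$$\xi^+_{i,t+1}=\sum_x\sqrt{\mu^+_i(x)}\;\zeta_{x,t+1},$$
$$\xi^-_{i,t+1}=\sum_x\sqrt{\mu^-_i(x)}\,\big(\zeta_{x,t+1}\cos\theta_i(x)+\zeta'_{x,t+1}\sin\theta_i(x)\big).$$

Given the first $t$ rounds, the vector $(\xi^\pm_{i,t+1})_i$ is centred Gaussian with covariance matrix $\rho^\pm(u_t^\pm)$. This matrix has unit diagonal. So for each fixed vertex and sign, $\xi^\pm_{i,1},\dots,\xi^\pm_{i,T}$ are **exactly** independent standard Gaussians. In particular,
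$$\mathbb Eu^\pm_{i,t}=a_t,\qquad\mathbb E(u^\pm_{i,t})^2=1,$$
and
$$Z_i^\pm=T^{-1/2}\sum_{t<T}u^\pm_{i,t}\,\xi^\pm_{i,t+1}$$
has the law of $Z$ in Lemma 5.

The measure $\mu_i$ depends only on the coordinates of $u$ within distance $L-1$ of $i$. By induction, $\xi^\pm_{i,t}$ depends only on the labels within distance $tL$ of $i$. Thus $Z^\pm$ is local, and so are $u_t^\pm$ and $(N_i(u_t^\pm))_i$ for $t<T$.

Define
$$F^\pm(u)=\sum_{i,j}w_{ij}\,u_iu_j\,\rho^\pm_{ij}(u).$$
Orthogonality of martingale increments gives
$$Q(Z^+)=\frac1T\sum_{t<T}\mathbb EF^+(u_t^+),\qquad Q(Z^-)=\frac1T\sum_{t<T}\mathbb EF^-(u_t^-). \tag{10}$$

**Lemma 9.** Let $t<T$, and let $u$ be either $u_t^+$ or $u_t^-$. Then
$$\mathbb E\big[F^+(u)-F^-(u)\big]\ge\big(4(1-\eta)a_t-o(1)\big)\beta .$$

*Proof.* By Lemma 8(b), (7) and the symmetry of $W$,
$$F^+(u)-F^-(u)\ge4(1-\eta)\sum_{i,j}w_{ij}\sqrt{p_{ij}}\;u_iu_j^2N_i^{-1/2}-o(\beta). \tag{11}$$

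We have $\mathbb EN_i=1$. By Lemma 7 and (5),
$$\sum_i\operatorname{Var}N_i=\sum_{i\ne j}p_{ij}\operatorname{Cov}(N_i,u_j^2)=O(\beta)=o(n).$$
Hence $\sum_i\mathbb E|N_i^{-1/2}-1|=o(n)$. Also $\sum_jw_{ij}\sqrt{p_{ij}}\le\sqrt{3/d}$ for each $i$. So replacing $N_i$ by 1 changes the expectation of the sum in (11) by $o(\beta)$.

Next, $\mathbb E[u_iu_j^2]=a_t+\operatorname{Cov}(u_i,u_j^2)$. By Lemma 7, the covariance terms contribute $O(d^{-1/2}\Lambda)=o(\beta)$. What remains is $a_t\sum_{i,j}w_{ij}\sqrt{p_{ij}}$, and (4) finishes the proof. ∎

### 3.4 Comparing the processes

Lemma 9 compares $F^+$ and $F^-$ at the same argument, whereas the arguments in (10) differ. The next lemma closes this gap.

**Lemma 10.** For each $t<T$, we have $\mathbb EF^+(u_t^+)-\mathbb EF^+(u_t^-)=o(\beta)$.

*Proof.* Consider two arrays $(X^+_\alpha)_{\alpha\in I}$ and $(X^-_\alpha)_{\alpha\in I}$ of real random variables whose second moments are $O(1)$. The index set may depend on $W$. Call the arrays *indistinguishable* if, for every fixed $k$ and every fixed bounded continuous $\varphi:\mathbb R^k\to\mathbb R$,
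$$\sup_{\alpha_1,\dots,\alpha_k}\big|\mathbb E\varphi(X^+_{\alpha_1},\dots,X^+_{\alpha_k})-\mathbb E\varphi(X^-_{\alpha_1},\dots,X^-_{\alpha_k})\big|=o(1).$$
By the moment bound it suffices to test compactly supported $\varphi$, and these are uniformly continuous. The following three operations preserve indistinguishability.

1. Adjoin to both arrays the entries $\psi(X^\pm_{\alpha_1},\dots,X^\pm_{\alpha_m})$, for a fixed bounded continuous $\psi$ and any collection of index tuples.
2. Adjoin to both arrays any collection of convex combinations $\sum_\alpha c_\alpha X_\alpha^\pm$. Here the coefficients are deterministic and the same for both signs, and the entries used are bounded by a fixed constant.
3. Change the entries by amounts that are uniformly $o(1)$.

Operation 1 is composition of functions. Operation 3 is justified by uniform continuity.

For operation 2, sample $m$ indices independently from the distribution $(c_\alpha)$, independently of the arrays. The mean of the sampled entries is within $O(m^{-1/2})$ of the convex combination in $L^2$. Do this for each argument of $\varphi$, using the same indices for both signs. By uniform continuity, each expectation changes by an amount that tends to 0 as $m\to\infty$, uniformly in everything else. For fixed $m$, condition on the sampled indices and apply the definition to at most $km$ entries. Now let $d\to\infty$ and then $m\to\infty$.

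We show by induction on $t$ that the arrays $(\xi^\pm_{i,s})_{i\in V,\,s\le t}$ are indistinguishable. For $t=0$ there is nothing to prove. Assume the claim for $t$. We adjoin the constants 0 and 1, and then the following quantities in turn, evaluated at $u=u_t^+$ in one array and at $u=u_t^-$ in the other. All of them lie in fixed compact intervals, and $N_i\ge b^{-2}$.

- The coordinates $u_i$ and their squares, by operation 1.
- The numbers $N_i$, by operation 2.
- The ratios $P_{ij}/p_{ij}$ for $p_{ij}>0$, and all products of fewer than $L$ of them, by operation 1. Each ratio is $u_j^2/N_i$ or $1/N_i$.
- The ratios $r_i(x)=\mu_i(x)/\bar\mu_i(x)$ for $\bar\mu_i(x)>0$, by operation 2. Each is a convex combination of the preceding products, taken over the walks from $i$ to $x$ of length less than $L$. The coefficients are proportional to the probabilities of these walks under $p$.
- The numbers $\sqrt{r_i(x)r_j(x)}$, by operation 1, and then, for $\bar\rho_{ij}>0$, the convex combinations
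$$\frac{\rho^+_{ij}(u)}{\bar\rho_{ij}}=\sum_x\frac{\sqrt{\bar\mu_i(x)\bar\mu_j(x)}}{\bar\rho_{ij}}\,\sqrt{r_i(x)r_j(x)} .$$
- The numbers $\rho_{ij}^+(u)$, which are convex combinations of the last quantities and 0. If $\bar\rho_{ij}=0$, then $\rho^+_{ij}(u)=0$.

Testing with the product of $u_i$, $u_j$ and $\rho^+_{ij}/\bar\rho_{ij}$ gives
$$\Big|\mathbb E\big[u^+_{i,t}u^+_{j,t}\,\rho^+_{ij}(u^+_t)\big]-\mathbb E\big[u^-_{i,t}u^-_{j,t}\,\rho^+_{ij}(u^-_t)\big]\Big|=o(1)\,\bar\rho_{ij}. \tag{12}$$

By Lemma 8(a) and operation 3, we may now replace the entries $\rho^+_{ij}(u_t^-)$ of the minus array by $\rho^-_{ij}(u_t^-)$. Each array then contains the conditional covariances of its own next round.

Take a bounded continuous function of $k$ of the variables $\xi^\pm_{i,s}$, $s\le t+1$. Its conditional expectation given the first $t$ rounds is a bounded continuous function of at most $k$ earlier variables and at most $k^2$ of these covariances. This function is the same for both signs. It is defined on a closed set, so it has a bounded continuous extension to the whole space. This proves the claim for $t+1$.

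Thus (12) holds for every $t<T$. Multiply it by $w_{ij}$, sum, and use (7). ∎

### 3.5 Rounding

Lemma 8(a) gives $F^+\ge(F^+-F^-)/2$. So (10) and Lemmas 5 and 9 give
$$Q(Z^+)\ge(2\kappa-4\eta-o(1))\beta .$$
Using Lemma 10 as well,
$$Q(Z^+)-Q(Z^-)=\frac1T\sum_{t<T}\mathbb E\big[F^+(u_t^-)-F^-(u_t^-)\big]+o(\beta)\ge(4\kappa-8\eta-o(1))\beta .$$

Fix a sign and omit it from the notation. Put $x_i=\operatorname{clip}Z_i$ and $e_i=Z_i-x_i$. Then $\|e_i\|_2\le\eta$, $\|Z_i\|_2=1$ and $|\mathbb Ex_i|\le\eta$. Moreover,
$$\operatorname{Cov}(Z_i,Z_j)-\operatorname{Cov}(x_i,x_j)=\operatorname{Cov}(e_i,Z_j)+\operatorname{Cov}(x_i,e_j).$$
By Lemma 7, the sum $\sum_{i,j}w_{ij}\operatorname{Cov}(x_i,x_j)$ is within $2\eta\Lambda$ of $Q(Z)$, and has absolute value at most $\Lambda$.

Use the uniform variable at $i$ to choose $\sigma_i\in\{\pm1\}$ with conditional mean $(x_i-\mathbb Ex_i)/(1+\eta)$, which lies in $[-1,1]$. Then $\sigma$ is centred and local, and
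$$Q(\sigma)=(1+\eta)^{-2}\sum_{i,j}w_{ij}\operatorname{Cov}(x_i,x_j).$$
Hence $|Q(\sigma)-Q(Z)|\le4\eta\Lambda\le28\eta\beta$. Since $\eta=\varepsilon/100$, both inequalities for $\sigma^\pm$ follow when $d$ is large.

Finally, put $g_i^\pm=\xi^\pm_{i,1}$. These vectors are centred and local, with unit variances. Since $\upsilon_0=1$, Lemma 9 with $t=0$ gives
$$Q(g^+)-Q(g^-)\ge(4-4\eta-o(1))\beta .$$
This completes the proof of Theorem 6. ∎

## 4. The deterministic bounds

Apply Theorem 6 to the schedule of Lemma 4. For Theorem 3, the explicit schedule suffices. Let $C$ be the constant in (3), and assume that $n\ge d^{C+2}$.

**The deterministic part of Theorem 1.** Let $W$ be the adjacency matrix of $G$ divided by $d$. It is $d$-admissible. The cut defined by $\sigma\in\{\pm1\}^n$ has $\frac d4(n-\sigma^{\mathsf T}W\sigma)$ edges.

Moving at most $|\sum_i\sigma_i|$ vertices turns this cut into a bisection. For $\sigma=\sigma^\pm$, (3) shows that this changes the expected size of the cut by at most $d\sqrt{d^Cn}\le n$. Therefore
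$$\operatorname{minbis}(G)\le\frac{dn}4-\frac{2P_*-\varepsilon}4\sqrt d\,n+n,$$
$$\operatorname{maxbis}(G)-\operatorname{minbis}(G)\ge\frac{4P_*-\varepsilon}4\sqrt d\,n-2n .$$
For large $d$ these imply the three stated bounds, since $h(G)\le\operatorname{minbis}(G)/\lfloor n/2\rfloor$. ∎

**Theorems 2(a) and 3.** We may assume that $\delta\le2/\sqrt d$. Cuts around single vertices show that every weighted degree of $H$ lies in $[1-\delta,1+\delta]$. Let $W$ be the weight matrix of $H$ divided by $1+\delta$. Then $W$ is $d$-admissible, and
$$(1-2\delta)\,x^{\mathsf T}\mathcal L_Kx\le x^{\mathsf T}\mathcal L_Wx\le x^{\mathsf T}\mathcal L_Kx$$
for every $x$ to which (1) applies.

Take $X^\pm=\sigma^\pm$ for a cut sparsifier, and $X^\pm=g^\pm$ for a spectral sparsifier. By (3), each of these vectors $X$ satisfies
$$\mathbb E\,X^{\mathsf T}\mathcal L_WX=\sum_{i,j}w_{ij}-Q(X),\qquad\mathbb E\,X^{\mathsf T}\mathcal L_KX=\frac{n^2-\mathbb E(\sum_iX_i)^2}{n-1}\in[n-d^C,\,n+2].$$
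Consequently
$$Q(X^+)-Q(X^-)\le n+2-(1-2\delta)(n-d^C)\le2\delta n+o(\beta).$$
Theorem 6 now gives both lower bounds on $\delta$. ∎

## 5. Random regular graphs

For a set $S$ of vertices in a $d$-regular graph, put
$$D(S)=e(S,S^c)-d\,\frac{|S|(n-|S|)}n .$$

**Proposition 11.** For every $\varepsilon>0$ and every sufficiently large fixed $d$, a random $d$-regular graph a.a.s. satisfies
$$|D(S)|\le(2P_*+\varepsilon)\sqrt d\;\frac{|S|(n-|S|)}n\qquad\text{for all }S .$$

This is Theorem 2(b). It also gives $h\ge\frac12\big(d-(2P_*+\varepsilon)\sqrt d\big)$, which completes Theorem 1. The main point is that unbalanced cuts are no worse than bisections.

### 5.1 The unbalanced Parisi functional

Fix $\alpha\in(0,1/2)$. Put $m=1-2\alpha$, $q=m^2$ and $\tau=1-q=4\alpha(1-\alpha)$. For $\lambda\in\mathbb R$ and a nonnegative, nondecreasing, right-continuous step function $g$ on $[0,\tau)$, let $U$ solve
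$$U_t+\tfrac12\big(U_{xx}+g(t)U_x^2\big)=0,\qquad U(\tau,x)=\max_{z\in\{1-m,\,-1-m\}}\big(zx+\lambda(z^2-\tau)\big).$$
Define
$$\mathcal E(\alpha)=\inf_{g,\lambda}\Big(U(0,0)-\frac12\int_0^\tau t\,g(t)\,dt\Big).$$

**Fact B** (Jagannath and Sen [17, Theorem 1.2 and Lemmas 2.1, 2.2]; see [6, Section 2] for the combined statement). For every $\varepsilon>0$ and $d\ge d_0(\alpha,\varepsilon)$, a random $d$-regular graph a.a.s. satisfies
$$|D(S)|\le\big(\tfrac12\mathcal E(\alpha)+\varepsilon\big)\sqrt d\,n\qquad\text{whenever }|S|=\lfloor\alpha n\rfloor .$$

The equation in those papers has coefficient 2 in place of $\frac12$. If $u$ is their solution with parameters $g/2$ and $2\lambda$, then $U(t,x)=\frac12u(t,-2x)-\lambda\tau$, so their functional is twice ours. Restricting the infimum to step functions can only weaken their bound.

The next inequality was suggested by the generalised TAP decomposition of [9]. Its proof uses the stochastic control view of (2), as in [3].

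**Lemma 12.** $\mathcal E(\alpha)\le4\alpha(1-\alpha)P_*$.

*Proof.* Let $\gamma$ be a step function allowed in the definition of $\mathcal P$, and let $\Phi=\Phi_\gamma$. Take $g(t)=\gamma(q+t)$ and put $\Gamma(t)=\int_t^\tau g$.

Both values of $z$ satisfy $z^2-\tau=-2mz$. So $U(\tau,x)=|x+c|-m(x+c)$, where $c=-2m\lambda$ can be any real number. Direct substitution shows that
$$U(t,x)=\Phi\big(q+t,\ x+c-m\Gamma(t)\big)-m(x+c)+\tfrac12m^2\,\Gamma(t).$$
Optimising over $c$ gives
$$\mathcal E(\alpha)\le J-\frac12\int_q^1t\gamma(t)\,dt,\qquad\text{where }J=\inf_y\big(\Phi(q,y)-my\big). \tag{13}$$

Let $M$ be the martingale of a schedule of value $P_*$. Rescale it to $[0,q]$ by setting $B'_t=mB_{t/q}$ and $M'_t=mM_{t/q}$. Then $B'$ is a standard Brownian motion, and
$$|M'_q|\le m,\qquad\mathbb E(M'_t)^2=t,\qquad\mathbb E[M'_qB'_q]=qP_* .$$

Put $Y_t=B'_t+\int_0^t\gamma(s)M'_s\,ds$. By (2), the drift of $\Phi(t,Y_t)$ is
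$$\gamma\big(M'_t\Phi_x-\tfrac12\Phi_x^2\big)\le\tfrac12\gamma\,(M'_t)^2 .$$
Hence
$$\mathbb E\Phi(q,Y_q)\le\Phi(0,0)+\frac12\int_0^qt\gamma(t)\,dt .$$
Since $\Phi$ is even, $\Phi(q,y)\ge J+m|y|$. Therefore
$$\mathbb E\Phi(q,Y_q)\ge J+\mathbb E[M'_qY_q]=J+qP_*+\int_0^qt\gamma(t)\,dt .$$

Combining these two bounds with (13) gives $\mathcal E(\alpha)\le\mathcal P(\gamma)-qP_*$. Taking the infimum over $\gamma$ gives $\mathcal E(\alpha)\le(1-q)P_*$. ∎

### 5.2 Proof of Proposition 11

By symmetry we may assume that $1\le k=|S|=\alpha n\le n/2$.

**Small sets.** We use the pairing model. For fixed $d$, any property that holds a.a.s. there also holds a.a.s. for random simple $d$-regular graphs.

Let $X$ be the number of pairs inside $S$, and let $\bar X=\mathbb EX=\binom{dk}2/(dn-1)$. Then
$$D(S)=dk\alpha-2X,\qquad0\le dk\alpha-2\bar X\le1 .$$

Generate the pairing by placing the $dn$ points in uniformly random order and pairing consecutive positions. Then $X$ is a sum of negatively associated indicators [19], so the Chernoff bounds apply [11].

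Put $c=P_*/4$ and $t=ck\sqrt d$. We claim that there is an absolute constant $\alpha_0>0$ such that, for large $d$,
$$\Pr(|X-\bar X|\ge t)\le2(\alpha/e)^{2k}\qquad\text{whenever }\alpha\le\alpha_0 . \tag{14}$$

- If $\alpha\ge1/d$, then $2\bar X+t\le2dk\sqrt\alpha$. The probability is at most
$$2\exp\Big(-\frac{t^2}{2\bar X+t}\Big)\le2\exp\Big(-\frac{c^2k}{2\sqrt\alpha}\Big),$$
which gives (14) if $\alpha_0$ is small enough.
- If $\alpha<1/d$, then $\bar X<t$, and $e\bar X/t\le e\sqrt\alpha/(2c)\le\alpha^{1/4}$ for large $d$. The probability is at most $\Pr(X\ge t)\le(e\bar X/t)^t\le\alpha^{ck\sqrt d/4}$, which again gives (14).

There are at most $(e/\alpha)^k$ sets of size $k$, and $\sum_{1\le k\le n}(k/(en))^k=o(1)$. So a.a.s. every set with $\alpha\le\alpha_0$ satisfies
$$|D(S)|\le2t+1\le P_*k\sqrt d\le2P_*\sqrt d\,k(1-\alpha).$$

**Large sets.** Let $A$ be the adjacency matrix, and put $A_0=A-\frac dn\mathbf 1\mathbf 1^{\mathsf T}$. Friedman's theorem [14] gives $\|A_0\|\le2\sqrt d$ a.a.s. Since $D(S)=-\mathbf 1_S^{\mathsf T}A_0\mathbf 1_S$, it follows that
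$$|D(S)-D(S')|\le4\sqrt{dn\,|S\triangle S'|}\qquad\text{for all }S,S'. \tag{15}$$

Fix $\varepsilon'\in(0,1)$ and a finite $\varepsilon'$-net of $[\alpha_0,1/2]$ contained in $(0,1/2)$. Apply Fact B and Lemma 12, with error $\varepsilon'$, at each point of the net. Then use (15) to pass to all other sizes. For large $d$, a.a.s. every set with $\alpha\in[\alpha_0,1/2]$ satisfies
$$|D(S)|\le\big(2P_*\alpha(1-\alpha)+O(\sqrt{\varepsilon'})\big)\sqrt d\,n ,$$
with an absolute implied constant. Since $\alpha(1-\alpha)\ge\alpha_0/2$, a sufficiently small $\varepsilon'$ gives the result. ∎
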